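\documentclass{elsarticle}

\usepackage{amssymb,amsfonts,amsthm,amsmath,enumerate}

\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Sep}{\mathfrak{S}}
\newcommand{\tA}{\widetilde{A}}
\DeclareMathOperator{\Her}{Her}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{$C^*$-algebras with discontinuous homomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that all homomorphisms from a $C^*$-algebra $A$ into Banach algebras are continuous if an ultrapower
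of $A$ has only finitely many irreducible representations of each finite dimension or, equivalently, if every
algebraic quotient of $A$ satisfying a polynomial identity is finite-dimensional. Under the continuum hypothesis,
the converse holds for every $A$ of at most the cardinality of the continuum, hence for every separable~$A$.
The second form of the criterion extends to $C^*$-Segal algebras.
\end{abstract}

\maketitle

\section{Introduction}\label{sect:intro}

\noindent
Proper dense ideals of $C^*$-algebras enter Banach algebra theory in two ways. The ideal may carry a complete
norm of its own, which leads to the \textit{$C^*$-Segal algebras\/} of Kauppi and Mathieu~\cite{KM}. Or the
quotient may carry an algebra norm, in which case the quotient mapping is a discontinuous homomorphism.
The second possibility goes back to a question of Kaplansky on algebra norms on $C(X)$. It was analyzed by Bade and
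Curtis~\cite{BC}, and Dales~\cite{D1} and Esterle~\cite{E1} showed that, under the continuum hypothesis~(CH), every
infinite-dimensional commutative $C^*$-algebra has a discontinuous homomorphism. By work of Solovay and Woodin,
this cannot be proved in ZFC; see~\cite{DW}. In contrast, all homomorphisms from the algebras of bounded and of
compact operators on a Hilbert space are continuous~\cite{J}.

The problem of deciding which noncommutative $C^*$-algebras have discontinuous homomorphisms was taken up by
Sinclair~\cite{S} and by Albrecht and Dales~\cite{AD}; see also~\cite{Ru,D2}. Assuming CH, Albrecht and Dales
obtained such a homomorphism whenever there are infinitely many irreducible representations of one finite
dimension, and they conjectured that there is none otherwise. Positive results were confined to special classes,
such as closed ideals of $AW^*$-algebras~\cite{AD} and AF-algebras together with some other inductive
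limits~\cite{Er}.

Here we give an exact criterion: the condition of Albrecht and Dales has to be imposed on an ultrapower of the
algebra. This is sufficient for automatic continuity in ZFC, for every $C^*$-algebra. Under CH it is also necessary
for every $C^*$-algebra of cardinality at most $2^{\aleph_0}$, which includes all those acting faithfully on a
separable Hilbert space. For these algebras, if there is any discontinuous homomorphism, then there is one with
values in the matrices over a commutative Banach algebra.

The main difficulty is to extract commutativity from a quotient by a dense ideal, where there is no topology to work
with. Finiteness properties of the continuity ideal produce a totally ordered corner of such a quotient. In this
corner the orbit of a self-adjoint element under a unitary is either convex or concave, and a bounded convex
sequence indexed by the integers is constant. To use this observation one has to sum infinitely many error terms
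inside a non-closed ideal. We show that the spectral radius formula allows this, at the price of a slight
enlargement of the ideal.

Section~\ref{sect:ideals} carries out this programme for what we call tame ideals (Definition~\ref{def:tame}); its
outcome is Theorem~\ref{thm:tame}. In Section~\ref{sect:hom} we relate ultrapowers to polynomial identities
(Theorem~\ref{thm:equiv}) and prove our main result, Theorem~\ref{thm:main}. As consequences, the conjecture of
Albrecht and Dales holds for all $C^*$-algebras of real rank zero or of finite nuclear dimension
(Corollary~\ref{cor:classes}), and the criterion carries over to $C^*$-Segal algebras (Corollary~\ref{cor:segal}).

\section{Non-closed ideals of $C^*$-algebras}\label{sect:ideals}

\noindent
The goal of this section is to construct matrix representations over non-archimedean fields from certain
non-closed ideals.

\subsection{Notation and basic definitions}

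\noindent
The letter $A$ always stands for a $C^*$-algebra, and $\tA=A\oplus\CC1$. For $a\in A_+$ we put
$\Her(a):=\overline{aAa}$. Ideals are two-sided, are linear subspaces, and need not be closed. A product of subspaces
means the linear span of the products. Homomorphisms are complex-linear and need not respect involutions.
Irreducible representations on Hilbert space are counted up to unitary equivalence.

We rely on the following result of Gardella, Kitamura and Thiel~\cite{GKT}.

\begin{lemma}\label{lem:gkt}
For an ideal $Q$ of $A$, these conditions are equivalent:
\begin{enumerate}\itemsep0pt
\item[\rm(a)] $Q$ is semiprime;
\item[\rm(b)] $Q=Q^2$;
\item[\rm(c)] $Q_+:=Q\cap A_+$ is closed under square roots.
\end{enumerate}
If they hold, then $Q$ is spanned by $Q_+$, and $0\le a\le b\in Q$ implies $a\in Q$.
\end{lemma}

Thus sums and directed unions of semiprime ideals are semiprime. A semiprime ideal $Q$ contains $x$ whenever it
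contains $x^*x$, because $x\in A|x|^{1/2}$. It contains a positive element whenever it contains one of its powers,
and it contains $x_\pm$ whenever it contains $x=x^*$.

\begin{lemma}\label{lem:basic}
Let $I$ be an ideal of~$A$.
\begin{enumerate}\itemsep0pt
\item[\rm(i)] If $I$ has finite codimension, then it is closed.
\item[\rm(ii)] If $J$ is a closed ideal with $J\not\subseteq I$, then some $y\in J_+$ has no power in~$I$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Every element of $\overline I/I$ has a lift of norm less than one and so is quasi-invertible. Being
finite-dimensional, $\overline I/I$ is therefore nilpotent. Since $\overline I$ is its own square, $\overline I=I$.

(ii) Take $x\in J_+\setminus I$ with $\|x\|<1$, and obtain $y$ by applying the function $1/\log(1/t)$ to~$x$.
Then $x\in y^mA$ for all $m\in\NN$.
\end{proof}

\begin{definition}\label{def:gen}
Let $F$ be an ordered field containing $\RR$, and let $K=F(i)$. Give $M_d(K)$ the conjugate transpose as its
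involution. A \textit{generalized representation\/} of $A$ of \textit{degree\/}~$d$ is a $*$-homomorphism
$\rho\colon A\to M_d(K)$.
\end{definition}

We extend $\rho$ unitally to~$\tA$. As $\|x\|^2-x^*x$ is of the form $y^*y$ in $\tA$, we have
\begin{equation}\label{eq:bounded}
\xi^*\rho(x)^*\rho(x)\xi\le\|x\|^2\,\xi^*\xi\qquad(x\in\tA,\ \xi\in K^d).
\end{equation}

\subsection{Enlarging a semiprime ideal}

\noindent
For $k\ge0$, let $\varphi_k$ be the function on $[0,\infty)$ which equals $1$ at $2^{-k}$, vanishes outside
$(2^{-k-1},2^{1-k})$ and is interpolated linearly in between. Then $\varphi_k\varphi_l=0$ for $|k-l|\ge2$, and
$\sum_{k\ge m}\varphi_k=1$ on $(0,2^{-m}]$. The next lemma converts approximate domination into membership of an ideal.

\begin{lemma}\label{lem:domination}
Let $Q$ be an ideal of $A$, let $a\in A_+$ and $b\in Q_+$, and let $g$ be a continuous function on $[0,\infty)$.
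Suppose that, for all large $k$, there is $\kappa_k\ge1$ such that
\[
a\le8^{-k}+\kappa_kb\qquad\text{and}\qquad|g(t)|\le16^{-k}\kappa_k^{-1}\quad(0\le t\le2^{1-k}).
\]
Then $g(a)\in Q$.
\end{lemma}
\begin{proof}
Let the hypotheses hold for $k\ge m$, where $m\ge3$. They imply that $a\in\overline Q$. Since $Q$ contains the
Pedersen ideal of $\overline Q$ \cite[Section~5.6]{P}, it contains every function of $a$ which vanishes near~$0$.
After multiplying $g$ by a cut-off function, we may therefore assume that $g$ vanishes on $[2^{-m},\infty)$.

Put $r_k:=(1+8^k\kappa_kb)^{-1}$. Then $r_kar_k\le8^{-k}$ and $\varphi_k(a)^2\le2^{k+1}a$, so
$\|r_k\varphi_k(a)\|^2\le2\cdot4^{-k}$. Hence $w:=1-\sum_{k\ge m}r_k\varphi_k(a)$ is invertible in $\tA$, and
\[
wg(a)=\sum_{k\ge m}(1-r_k)\varphi_k(a)g(a)=b\sum_{k\ge m}8^k\kappa_k\,r_k\varphi_k(a)g(a).
\]
The $k$th term of the last series has norm at most $2^{-k}$. Thus $g(a)\in w^{-1}bA\subseteq Q$.
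\end{proof}

\begin{definition}\label{def:sharp}
Let $Q$ be a semiprime ideal of~$A$. Denote by $\mathcal C$ the set of those $a\in A_+$ for which there are
$b\in Q_+$ and a real polynomial $q$ with
\[
a\le\tfrac1m+e^{q(m)}b\qquad(m\in\NN).
\]
We put $Q^\#:=\{x\in A: x^*x\in\mathcal C\}$.
\end{definition}

\begin{lemma}\label{lem:sharp}
The set $Q^\#$ is a semiprime ideal which contains $Q$ and has positive part~$\mathcal C$.
A $C^*$-subalgebra of $A$ which is contained in $Q^\#$ is contained in~$Q$.
\end{lemma}
\begin{proof}
The set $\mathcal C$ is hereditary and contains~$Q_+$. On replacing $m$ by a multiple, we see that it is closed under
sums, positive multiples and the mappings $a\mapsto y^*ay$ with $y\in A$. Hence $Q^\#$ is an ideal containing~$Q$.
Moreover, $\mathcal C$ is closed under squares, and it is closed under square roots because
\[
a^{1/2}\le\tfrac1{2m}+ma\le\tfrac1m+me^{q(2m^2)}b.
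\]
So $Q^\#$ has positive part $\mathcal C$ and is semiprime.

Let $g(t):=\exp(-e^{1/t})$, an increasing homeomorphism of $[0,\infty)$ onto $[0,1/e)$.
Lemma~\ref{lem:domination}, with $\kappa_k=1+e^{q(8^k)}$, shows that $g(a)\in Q$ for every $a\in\mathcal C$.
If $H\subseteq Q^\#$ is a $C^*$-subalgebra, then every element of $H_+$ of norm less than $1/e$ equals $g(a)$ for
some $a\in H_+\subseteq\mathcal C$. Thus $H\subseteq Q$.
\end{proof}

\subsection{Tame ideals}

\noindent
The following definition isolates what we shall need to know about the continuity ideal of a homomorphism.

\begin{definition}\label{def:tame}
A semiprime ideal $I$ of $A$ is called \textit{tame\/} if
\begin{enumerate}\itemsep0pt
\item[(T1)] every sequence of mutually orthogonal elements of $A_+$ has a term in~$I$;
\item[(T2)] whenever $c\in A_+$, $u\in\tA$ is unitary and $c-\frac12u^*cu\in I$, we have $c\in I$.
\end{enumerate}
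\end{definition}

It is classical that quotients of rings of real continuous functions by prime ideals are totally ordered
\cite[Chapter~14]{GJ}. The next result is our noncommutative substitute. Its first step imitates the choice of a
uniform one-sided ideal in Goldie's theory.

\begin{proposition}\label{prop:corner}
Let $I$ be a tame ideal of $A$, let $Q\supseteq I$ be a semiprime ideal, and let $f\in A_+\setminus Q$. Then there is
a hereditary $C^*$-subalgebra $H\subseteq\Her(f)$ such that
\begin{enumerate}\itemsep0pt
\item[\rm(i)] $x_+\in Q$ or $x_-\in Q$ for every self-adjoint $x\in H$;
\item[\rm(ii)] $H/(H\cap Q^\#)$ is non-zero and commutative.
\end{enumerate}
\end{proposition}
\begin{proof}
The argument has three steps.

\smallskip
Step 1. \textit{There is a hereditary $C^*$-subalgebra $H\subseteq\Her(f)$ with $H\not\subseteq Q$ and}
\begin{equation}\label{eq:uniform}
x=x^*\in H,\quad x_+\notin Q\quad\Longrightarrow\quad x_-\in I.
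\end{equation}
Otherwise, starting from $c_0=f$, we find recursively self-adjoint $x_k\in\Her(c_{k-1})$ with
$c_k:=(x_k)_+\notin Q$ and $d_k:=(x_k)_-\notin I$. As $d_kc_k=0$ and $d_l\in\Her(c_k)$ for $l>k$, the $d_k$ are
mutually orthogonal. This contradicts~(T1).

Assertion~(i) follows, and $H\not\subseteq Q^\#$ by Lemma~\ref{lem:sharp}.

\smallskip
Step 2. \textit{Let $\beta$ be conjugation by a unitary of $H+\CC1$, and let $p\in H_+\cap Q$. Then
$c:=\sum_{j\ge0}4^{-j}\beta^j(p)$ belongs to~$Q$}: Suppose not. Since $c=p+\frac14\beta(c)$, we have
\[
x:=c-2p=\tfrac12\beta(c)-c\in H.
\]
From $c\le x_++2p$ we get $x_+\notin Q$, so $x_-\in I$ by~\eqref{eq:uniform}. Iterating the inequality
$c\le\frac12\beta(c)+x_-$ gives
\[
c\le c':=\sum_{j\ge0}2^{-j}\beta^j(x_-).
\]
But $c'-\frac12\beta(c')=x_-\in I$, so $c'\in I$ by~(T2). Hence $c\in I\subseteq Q$, a contradiction.

\smallskip
Step 3. \textit{$H$ is commutative modulo~$Q^\#$}: Let $\alpha$ be conjugation by a unitary of $H+\CC1$, and let
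$b\in H$ be self-adjoint with $\|b\|\le\frac12$. As the unitaries span $H+\CC1$, it suffices to show that
$h:=\alpha(b)-b$ lies in~$Q^\#$. By~(i), we may change the sign of $b$ so that $h_-\in Q$.

Apply~(i) to $x:=\alpha(h)-h$. We have $h\le\alpha(h)+x_-$ and $h\le\alpha^{-1}(h)+\alpha^{-1}(x_+)$.
In either case there are $\beta\in\{\alpha,\alpha^{-1}\}$ and $p\in H_+\cap Q$ with $h\le\beta(h)+p$.
With $c\in Q_+$ as in Step~2, it follows that
\[
h\le\beta^j(h)+\sum_{l<j}\beta^l(p)\le\beta^j(h)+4^jc\qquad(j\ge0).
\]
The sum $\sum_{j=0}^{m-1}\beta^j(h)$ telescopes and so has norm at most $2\|b\|\le1$. Averaging over
$0\le j<m$, we obtain
\[
h_+=h+h_-\le\tfrac1m+4^m(c+h_-)\qquad(m\in\NN).
\]
Therefore $h_+\in Q^\#$, and so $h\in Q^\#$.
\end{proof}

A commutative corner gives rise to a module in the way familiar from the theory of prime rings.

\begin{lemma}\label{lem:module}
In the situation of Proposition~\textup{\ref{prop:corner}}, put $L:=\{x\in A:x^*x\in H\}$. There are an ordered field
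$F\supseteq\RR$ with $|F|\le|A|$ in which positive elements are squares, a vector space $V$ over $K=F(i)$ with a
positive definite hermitian form, an action of $A$ on $V$ by $K$-linear operators, and a mapping $x\mapsto[x]$ from
$L$ into $V$ such that
\begin{enumerate}\itemsep0pt
\item[\rm(i)] $\langle a\xi,\eta\rangle=\langle\xi,a^*\eta\rangle$ for all $a\in A$ and $\xi,\eta\in V$;
\item[\rm(ii)] $QV=0$ and $HV\ne0$;
\item[\rm(iii)] $xy^*\xi=\langle[y],\xi\rangle\,[x]$ for all $x,y\in L$ and $\xi\in V$;
\item[\rm(iv)] every $\xi\in V$ is a multiple of some $[x]$, and one can take $xx^*\in\Her(c)$ if\/
$c\in A_+$ and $\xi\in\Her(c)V$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $Z:=H/(H\cap Q^\#)$, let $Z_h$ be its self-adjoint part, and let $Z_+$ be the image of~$H_+$. Then $Z_+$ is the
set of squares in $Z_h$ and is closed under sums and products. We have $Z_+\cap-Z_+=\{0\}$ since $Q^\#$ is
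hereditary, and $Z_+\cup-Z_+=Z_h$ by Proposition~\ref{prop:corner}(i). If $0<z\le z'$, then $zz'\ge z^2>0$, as $Q^\#$
is semiprime. So $Z_h$ is a totally ordered real algebra without zero divisors. Let $F$ be its field of fractions;
then $Z\subseteq K$.

The set $L$ is a closed left ideal with $L\cap L^*=H$, so $LH\subseteq L$ and $L^*L\subseteq H$. Hence
$L/(L\cap Q^\#)$ is a left $A$-module and a right $Z$-module. Write $[x]$ for the class of $x\in L$, and let
$\langle[x],[y]\rangle$ be the class of $x^*y$ in~$Z$. This form is positive definite, and consequently the
$Z$-module is torsion-free. Let $V$ be the space of fractions $[x]/z$ with $0\ne z\in Z_h$, and extend the form and
the action to~$V$. Properties (i)--(iii) are now clear. For~(iv), bring a finite sum $\sum_jy_j[x_j]/z_j$ with
$y_j\in\Her(c)$ to a common denominator; the numerator is the class of an element of $L\cap\overline{cA}$.
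\end{proof}

If $V$ is finite-dimensional, then it has an orthonormal basis, and the action is a generalized representation.
We now show that a suitable choice of $Q$ forces this to happen.

\begin{theorem}\label{thm:tame}
Let $I$ be a non-closed tame ideal of a separable $C^*$-algebra~$A$. Then some generalized representation of $A$
vanishes on $I$ but not on~$\overline I$.
\end{theorem}
\begin{proof}
Choose a strictly positive element $f$ of $\overline I$. By adding a positive element of $\overline I\setminus I$,
we arrange that $f\notin I$. Let $Q$ be maximal among the semiprime ideals which contain $I$ but not~$f$.
Take $H\subseteq\Her(f)=\overline I$, $L$ and $V$ from Proposition~\ref{prop:corner} and Lemma~\ref{lem:module}.
Since $IV=0$ and $HV\ne0$, we only have to prove that $V$ is finite-dimensional. Assume that it is not.

For $a\in A$, let $\rk a:=\dim_KaV\in\{0,1,\dots,\infty\}$. As $a$ and $a^*a$ have the same kernel in $V$, they have
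the same rank. Call $c\in A_+$ \textit{large\/} if $\rk c<\infty$ while the ranks of the elements of $\Her(c)$ have no
finite bound.

\smallskip
Step 1. \textit{$f$ is large}: The ideal $Q+AHA$ is its own square and strictly contains $Q$, so it contains~$f$.
By Lemma~\ref{lem:module}(iii), the elements of $H$ have finite rank. Hence so does~$f$. On the other hand,
$L\subseteq\overline I$, and if $[x_1],\dots,[x_m]$ are non-zero and mutually orthogonal, then
$\sum_jx_jx_j^*\in\Her(f)$ has rank~$m$.

\smallskip
Step 2. \textit{If $c$ is large, then there are $c',d\in\Her(c)_+$ such that $c'$ is large, $d\notin I$ and $c'd=0$}:
The space $\Her(c)V$ is infinite-dimensional, so it contains a non-zero vector annihilated by~$c$.
By Lemma~\ref{lem:module}(iv), we can take this vector to be $[x]$ with $a:=xx^*\in\Her(c)$. Put
\[
d:=(a-c)_+\quad\text{and}\quad c':=(a-c)_-.
\]
As $d\ge a-c$, we have $\langle[x],d[x]\rangle\ge\langle[x],[x]\rangle^2>0$, whence $d\notin I$.
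As $c'^2=c'(c-a)$, the rank of $c'$ is finite.

Let $y\in\Her(c)_+$. Since $c\le s:=c'+xx^*$, we have $y\in\Her(s)$. Thus the limits
\[
y_1:=\lim_k\,y^{1/2}\bigl(s+\tfrac1k\bigr)^{-1/2}c'^{1/2}\quad\text{and}\quad
y_2:=\lim_k\,y^{1/2}\bigl(s+\tfrac1k\bigr)^{-1/2}x
\]
exist in norm, and $y=y_1y_1^*+y_2y_2^*$. Here $y_1^*y_1\in\Her(c')$ and $y_2\in L$. It follows that
$\rk y\le\rk(y_1^*y_1)+1$. Therefore the ranks in $\Her(c')$ have no finite bound.

\smallskip
Applying Step~2 repeatedly, beginning with $f$, we obtain a sequence of mutually orthogonal positive elements
outside~$I$. This contradicts~(T1).
\end{proof}

\section{Continuity of homomorphisms}\label{sect:hom}

\noindent
We first determine when generalized representations with non-closed kernel exist, and then show that they account
for the existence of discontinuous homomorphisms.

\subsection{Polynomial identities and ultrapowers}

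\noindent
Let $T_n(A)$ be the ideal generated algebraically by the values on $A$ of the standard polynomial
\[
s_{2n}(x_1,\dots,x_{2n}):=\sum_\sigma\sgn(\sigma)\,x_{\sigma(1)}\cdots x_{\sigma(2n)}.
\]
We need two classical theorems, for which see~\cite{Ro}. By the Amitsur--Levitzki theorem, $s_{2n}$ vanishes on
the $m\times m$ matrices over a field if and only if $m\le n$. By Posner's theorem, a prime algebra satisfying a
polynomial identity of degree at most $2n$ embeds in the $m\times m$ matrices over a field, for some $m\le n$.
The first theorem implies that $\overline{T_n(A)}$ is the intersection of the kernels of the irreducible
representations of dimension at most~$n$. So it has finite codimension precisely when there are only finitely many
such representations.

Let $X_{n,N}(A)$ denote the set of all sums
\[
\sum_{j=1}^Ny_j\,s_{2n}(a_{j,1},\dots,a_{j,2n})\,z_j
\]
with contractions $a_{j,l}\in A$ and $y_j,z_j\in\tA$. These sets are symmetric and increase with $N$ to $T_n(A)$,
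and $X_{n,N}(A)+X_{n,N'}(A)=X_{n,N+N'}(A)$. We say that a closed ideal $J$ is \textit{$n$-thick\/} in $A$ if there
is $N$ such that
\[
\dist\bigl(x,X_{n,N}(A)\bigr)\le\tfrac12\qquad(x\in J,\ \|x\|\le1).
\]
The idea that uniform bounds of this kind govern the finite-dimensional representations of ultraproducts is due to
Robert and R{\o}rdam~\cite{RR}, who worked with divisibility in the Cuntz semigroup. Thickness is only an approximate
condition, and generalized representations need not respect approximation. The next result bridges this gap.

\begin{proposition}\label{prop:thick}
If $J$ is $d^2$-thick in $A$, then every generalized representation $\rho\colon A\to M_d(K)$ vanishes on~$J$.
\end{proposition}
\begin{proof}
Put $n:=d^2$, and let $N$ witness thickness. There is a noncommutative polynomial $P$ in $r=N(2n+2)$ variables which
vanishes on matrices of size at most $n$ and whose values at contractions of $\tA$ include all of $X_{n,N}(A)$.
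In order to treat all elements of $J$ at once, let $\Gamma$ be the set of positive contractions in $J$, put
$B:=\ell^\infty(\Gamma,\tA)$, and define $h\in B$ by $h(\gamma):=\gamma$.

\smallskip
Step 1. \textit{Construction of a finitely generated $C^*$-subalgebra $D$ and of elements $p,b\in D_+$}:
For $k\ge0$, choose a contraction $e_k\in C^*(h)$ with $e_k\varphi_k(h)=\varphi_k(h)$. Thickness, applied in each
coordinate, gives an $r$-tuple $a_k$ of contractions in $B$ with $\|e_k-P(a_k)\|\le\frac34$. For $j\in\{0,1\}$ and each
monomial $w$ in $r$ noncommuting variables of degree at most $n$, including $w=1$, put
\[
v_{w,j}:=\sum_{k\equiv j\ (\mathrm{mod}\ 2)}2^{-k}\,w(a_k)\,\varphi_k(h).
\]
Let $D$ be the unital $C^*$-subalgebra of $B$ generated by $h$ and these finitely many elements. Choose self-adjoint
generators $x_1,\dots,x_s$ of $D$ of norm at most $1/(2s)$, and define
\[
\Phi(x):=\sum_{l=1}^sx_lxx_l,\qquad\Lambda(x):=(1-\Phi)^{-1}(x)=\sum_yy^*xy\qquad(x\in D),
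\]
where $y$ runs over all words in $x_1,\dots,x_s$, including the empty one. Note that $\sum_y\|y\|^2<\infty$.
Consider the Capelli polynomial
\[
C(\mathbf v,\mathbf y):=\sum_\sigma\sgn(\sigma)\,y_0v_{\sigma(0)}y_1v_{\sigma(1)}\cdots y_nv_{\sigma(n)},
\]
and put
\[
p:=\sum_{\mathbf v}\sum_{\mathbf y}C(\mathbf v,\mathbf y)^*C(\mathbf v,\mathbf y),\qquad b:=\Lambda(p).
\]
Here $\mathbf v$ runs over the $(n+1)$-tuples of elements $v_{w,j}$, and $\mathbf y$ runs over the $(n+1)$-tuples of
words. All coordinates of $p$ and $b$ lie in~$J$.

\smallskip
Step 2. \textit{$h$ lies in the closed ideal of $D$ generated by~$p$}: Suppose that $\pi$ is an irreducible
representation of $D$ with $\pi(p)=0$ and $\pi(h)\ne0$. By linearity and continuity,
$\pi(C(\mathbf v,\mathbf y))=0$ for all $\mathbf v$ as above and all $\mathbf y\in D^{n+1}$. It follows that, for every
vector $\xi$, the vectors $\pi(v_{w,j})\xi$ span a space of dimension at most~$n$. Indeed, if
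$\pi(v_0)\xi,\dots,\pi(v_n)\xi$ were linearly independent, Kadison's transitivity theorem would provide $y_l\in D$ with
$\pi(y_lv_m)\xi=\delta_{lm}\xi$, and then $\pi(C(\mathbf v,\mathbf y))\xi=\xi$.

Choose $k$ and a non-zero $\xi$ in the range of $\pi(\varphi_k(h))$, so that $\eta:=\pi(\varphi_k(h))\xi\ne0$.
Let $\widetilde\pi$ be a unital representation of $B$ whose restriction to $D$ contains~$\pi$. For $j\equiv k$ modulo
$2$, we have
\[
\pi(v_{w,j})\xi=2^{-k}\,\widetilde\pi(w(a_k))\eta.
\]
Let $W_m$ be the span of the vectors $\widetilde\pi(w(a_k))\eta$ with $\deg w\le m$. Then $\dim W_0=1$ and
$\dim W_n\le n$, so $W_m=W_{m+1}$ for some $m<n$. This space is invariant under the entries of $\widetilde\pi(a_k)$
and has dimension at most~$n$. Hence $\widetilde\pi(P(a_k))\eta=0$. But $\widetilde\pi(e_k)\eta=\eta$, which
contradicts the choice of~$a_k$.

\smallskip
Step 3. \textit{For each $k$ there is $\kappa_k\ge1$ with $h\le8^{-k}+\kappa_kb$}: If a state $\tau$ of $D$ vanishes at
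$b$, then $\tau(y^*py)=0$ for all words~$y$. So its GNS representation annihilates $p$, and $\tau(h)=0$ by Step~2.
Thus $\tau(b)$ is bounded away from zero on the compact set of states with $\tau(h)\ge8^{-k}$. The claim follows.

\smallskip
Step 4. \textit{$\rho(b(\gamma))=0$ for all $\gamma\in\Gamma$}: Put $\rho_\gamma(x):=\rho(x(\gamma))$ for $x\in D$, and
define a $K$-linear mapping on $M_d(K)$ by $\Phi'(X):=\sum_l\rho_\gamma(x_l)X\rho_\gamma(x_l)$. Let
$q(X):=\operatorname{tr}(X^*X)\in F$. By~\eqref{eq:bounded} and the Cauchy--Schwarz inequality,
\[
q(\Phi'(X))\le s\sum_{l=1}^s\|x_l\|^4q(X)\le\tfrac1{16}\,q(X).
\]
So $1-\Phi'$ is injective, hence has a $K$-linear inverse $\Lambda'$, and
$\rho_\gamma\circ\Lambda=\Lambda'\circ\rho_\gamma$. Summing successively over $y_0,\dots,y_n$, we see that the
contribution of $\mathbf v$ to $p$ is
\[
\sum_{\sigma,\sigma'}\sgn(\sigma\sigma')\,v_{\sigma(n)}^*\,
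\Lambda\Bigl(\cdots\Lambda\bigl(v_{\sigma(0)}^*\Lambda(1)v_{\sigma'(0)}\bigr)\cdots\Bigr)\,v_{\sigma'(n)}.
\]
Fix $\sigma$, and with it all the starred factors, and apply~$\rho_\gamma$. The sum over $\sigma'$ becomes the value of
an alternating $K$-multilinear mapping at $\rho_\gamma(v_0),\dots,\rho_\gamma(v_n)$. It is zero because
$n+1>\dim_KM_d(K)$. Thus $\rho_\gamma(p)=0$ and $\rho_\gamma(b)=\Lambda'(0)=0$.

\smallskip
To finish, choose an increasing homeomorphism $g$ of $[0,\infty)$ with $g(1)=1$ and
$g(2^{1-k})\le16^{-k}\kappa_k^{-1}$ for $k\ge2$. By Steps 3 and~4 and Lemma~\ref{lem:domination},
$g(\gamma)\in\ker\rho$ for all $\gamma\in\Gamma$. Since $\gamma\mapsto g(\gamma)$ maps $\Gamma$ onto itself,
$\rho$ vanishes on~$J$.
\end{proof}

From now on, $\omega$ is a free ultrafilter on $\NN$ and $A^\omega$ is the norm ultrapower of~$A$.

\begin{theorem}\label{thm:equiv}
For every $C^*$-algebra $A$, these conditions are equivalent:
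\begin{enumerate}\itemsep0pt
\item[\rm(a)] $A^\omega$ has only finitely many irreducible representations of each finite dimension;
\item[\rm(b)] every algebraic quotient of $A$ which satisfies a polynomial identity is finite-dimensional;
\item[\rm(c)] $T_n(A)$ has finite codimension for each~$n$;
\item[\rm(d)] for each $n$, some closed ideal of finite codimension is $n$-thick in~$A$;
\item[\rm(e)] every generalized representation of $A$ has closed kernel.
\end{enumerate}
\end{theorem}
\begin{proof}
(b) $\Leftrightarrow$ (c) Evidently (b) implies~(c). Assume (c), and let $A/I$ satisfy an identity of degree at
most~$2n$. By Posner's theorem, $T_n(A)$ lies in every prime ideal containing $I$, so each of its elements has a power
in~$I$. By Lemma~\ref{lem:basic}, $T_n(A)$ is closed and contained in~$I$.

(c) $\Rightarrow$ (d) The ideal $J:=T_n(A)$ is closed. By Baire's theorem, some $\overline{X_{n,N}(A)}$ has interior
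in~$J$. Taking differences and multiples, we find $N'$ such that $\overline{X_{n,N'}(A)}$ contains the unit ball of~$J$.

(d) $\Rightarrow$ (e) By Proposition~\ref{prop:thick}, the kernel contains a closed ideal of finite codimension.

(e) $\Rightarrow$ (c) Suppose that $T_n(A)$ has infinite codimension. There are two cases.

\textit{Case 1: $T_n(A)$ is closed.} Then there are inequivalent irreducible representations
$\pi_k\colon A\to M_d(\CC)$, $k\in\NN$, for some $d\le n$. They induce a generalized representation $\rho$ over the
field $\CC^\NN/\omega$. The closed ideal $J:=\{x:\lim_\omega\pi_k(x)=0\}$ has finite codimension, so only finitely many
$\pi_k$ vanish on it. Summing a series of positive elements, we get $a\in J_+$ with $\pi_k(a)\ne0$ for all
other~$k$. Then $\rho(a)\ne0$, whereas $\rho((a-\eps)_+)=0$ for every $\eps>0$. So (e) fails.

\textit{Case 2: $T_n(A)$ is not closed.} By Lemma~\ref{lem:basic}(ii), some positive $f\in\overline{T_n(A)}$ has no
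power in $T_n(A)$. Hence there is a prime ideal $Q\supseteq T_n(A)$ with $f\notin Q$. Embed $A/Q$ in the matrices over a
field, necessarily of characteristic zero. Positive elements outside $Q$ have non-nilpotent images, so $Q$
satisfies~(T1). It also satisfies (T2), since a matrix which is similar to twice itself is nilpotent. Apply
Proposition~\ref{prop:corner} and Lemma~\ref{lem:module} with $I=Q$. If $V$ contained non-zero mutually orthogonal
vectors $[x_0],\dots,[x_n]$, then
\[
s_{2n}(x_0x_0^*,\,x_0x_1^*,\,x_1x_1^*,\,x_1x_2^*,\dots,x_{n-1}x_{n-1}^*,\,x_{n-1}x_n^*)\in Q
\]
would act as a non-zero multiple of $x_0x_n^*$, which is impossible. Hence $\dim V\le n$. The resulting generalized
representation vanishes on $T_n(A)$ but not on $H\subseteq\overline{T_n(A)}$. Again (e) fails.

(d) $\Rightarrow$ (a) Let $J$ be $n$-thick and of finite codimension. An $n$-dimensional representation of $A^\omega$
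annihilates every $X_{n,N}(A^\omega)$. Its restriction to $J^\omega$ therefore has norm at most $\frac12$ and so is zero.
It remains to note that $A^\omega/J^\omega\cong A/J$.

(a) $\Rightarrow$ (d) Fix $n$ and write $X_N:=X_{n,N}(A)$. Finite-dimensional representations of $A$ extend to
$A^\omega$, so $J:=\overline{T_n(A)}$ has finite codimension. Suppose that $J$ is not $n$-thick. Since $\bigcup_NX_N$ is
dense in $J$, we can choose recursively contractions $x_j\in J$ and integers $N_1<N_2<\cdots$ with
\[
\dist(x_j,X_{N_j})<\tfrac14\quad\text{and}\quad\dist(x_{j+1},X_{2N_j})>\tfrac12.
\]
Then $\dist(x_j-x_l,X_{N_{j-1}})\ge\frac14$ whenever $l<j$. Every element of $T_n(A^\omega)$ is represented by a sequence
from a single~$X_N$. Hence the contractions $(x_{k+m})_k\in A^\omega$, for $m\in\NN$, have mutual distances at least
$\frac14$ modulo $\overline{T_n(A^\omega)}$. This ideal thus has infinite codimension, contrary to~(a).
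\end{proof}

\subsection{The continuity theorem}

\noindent
Let $\theta$ be a homomorphism from $A$ into a Banach algebra. Its \textit{separating space\/} $\Sep$ is the closed
subspace consisting of all limits of convergent sequences $(\theta(x_k))$ with $x_k\to0$. Its (left)
\textit{continuity ideal\/} is
\[
I_\theta:=\{x\in A:\theta(x)\Sep=0\}.
\]
Two standard facts will be used; see \cite[Section~5.2]{D2}. First, $y\mapsto\theta(xy)$ is continuous for each
$x\in I_\theta$. Second, by the stability lemma of Jewell and Sinclair~\cite{JS}, the sequence of subspaces
$\overline{\theta(x_1\cdots x_k)\Sep}$ is eventually constant for every sequence $(x_k)$ in~$A$. Apart from (T2), the
next lemma belongs to the circle of ideas in~\cite{S}, but we give the whole proof.

\begin{lemma}\label{lem:continuity}
If $\theta$ is discontinuous, then $I_\theta$ is a non-closed tame ideal.
\end{lemma}
\begin{proof}
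The set $I:=I_\theta$ is the kernel of the homomorphism $\lambda$ from $A$ into the bounded operators on $\Sep$ given by
$\lambda(x)\xi:=\theta(x)\xi$. In particular, it is an ideal.

Let $a\in I_+$, and put $\Sep_t:=\overline{\theta(a^t)\Sep}$ for $t>0$. The stability lemma, applied with
$x_k=a^{2^{-k-1}}$, gives $t\in(0,\frac12)$ and $\delta>0$ with $\Sep_t=\Sep_{t+\delta}$. Multiplying repeatedly by
$\theta(a^\delta)$, we get $\Sep_t=\Sep_{t+j\delta}$ for all $j$, and this space is zero for large~$j$. Hence
$a^{1/2}\in I$, and $I$ is semiprime.

Let $(d_k)$ be mutually orthogonal positive contractions, and put $x_k:=\sum_{j\ge k}2^{-j}d_j$. Then
$d_kx_1\cdots x_{k+1}=0$. By the stability lemma, $2^{-k^2}d_k^{k+1}=d_kx_1\cdots x_k\in I$ for large~$k$.
This proves~(T1).

Extend $\lambda$ unitally to~$\tA$. If $u\in\tA$ is unitary, then $\lambda(u)$ and $\lambda(u^*)$ have spectral radius
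one. If moreover $c-\frac12u^*cu\in I$, then
\[
\lambda(c)=2^{-j}\lambda(u^*)^j\lambda(c)\lambda(u)^j\longrightarrow0\qquad(j\to\infty).
\]
This proves~(T2).

Finally, suppose that $I$ is closed. If $A/I$ were infinite-dimensional, it would contain a self-adjoint element with
infinite spectrum, and functional calculus applied to a lift would contradict~(T1). So $I$ has finite codimension.
By Cohen's factorization theorem, each null sequence in $I$ has the form $(xy_k)$ with $x\in I$ and $y_k\to0$.
Hence $\theta$ is continuous on $I$, and therefore on~$A$.
\end{proof}

We can now prove the main result. For its second half we use Esterle's theorem \cite{E2} (see also
\cite[Section~5.7]{D2}): under CH, a non-unital commutative complex algebra without zero divisors and of cardinality
at most $2^{\aleph_0}$ admits an algebra norm.

\begin{theorem}\label{thm:main}
Let $A$ be a $C^*$-algebra.
\begin{enumerate}\itemsep0pt
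\item[\rm(i)] If $A^\omega$ has only finitely many irreducible representations of each finite dimension, then every
homomorphism from $A$ into a Banach algebra is continuous.
\item[\rm(ii)] Assume CH and $|A|\le2^{\aleph_0}$. If $A^\omega$ has infinitely many irreducible representations of some
finite dimension, then there is a discontinuous homomorphism from $A$ into $M_d(R)$ for some $d\in\NN$ and some
commutative Banach algebra~$R$.
\end{enumerate}
\end{theorem}
\begin{proof}
(i) Let $A$ be separable first. If $\theta$ were discontinuous, then Lemma~\ref{lem:continuity} and
Theorem~\ref{thm:tame} would give a generalized representation with non-closed kernel. This is excluded by
Theorem~\ref{thm:equiv}.

In general, Theorem~\ref{thm:equiv} provides for each $n$ a closed ideal $J_n$ of finite codimension which is $n$-thick
in $A$, say with constant~$N_n$. Given a null sequence in $A$, let $A_1$ be the $C^*$-subalgebra it generates. Choose
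separable $C^*$-subalgebras $A_1\subseteq A_2\subseteq\cdots$ such that, for all $j$ and $n$, every contraction in
$A_j\cap J_n$ has distance at most $\frac12$ from $X_{n,N_n}(A_{j+1})$. Let $A_\infty$ be the closure of their union.
The ideal $A_\infty\cap J_n$ has finite codimension in $A_\infty$. It is the closure of $\bigcup_j(A_j\cap J_n)$, so it is
$n$-thick in~$A_\infty$. By the separable case, every homomorphism is continuous on $A_\infty$, and hence maps the given
sequence to a null sequence.

(ii) By Theorem~\ref{thm:equiv} and the proof of its implication (e) $\Rightarrow$ (c), there is a generalized
representation $\rho\colon A\to M_d(K)$ with non-closed kernel and $|K|=2^{\aleph_0}$. Put
\begin{align*}
\mathcal O&:=\{z\in K:\bar zz\le m\text{ for some }m\in\NN\},\\
\mathfrak m&:=\{z\in K:\bar zz\le1/m\text{ for all }m\in\NN\}.
\end{align*}
Then $\mathcal O=\CC\oplus\mathfrak m$, and $\rho(A)\subseteq M_d(\mathcal O)$ by~\eqref{eq:bounded}. By Esterle's
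theorem, $\mathfrak m$ has an algebra norm, and so does its unitization~$\mathcal O$. Let $R$ be the completion
of~$\mathcal O$. Then $\rho\colon A\to M_d(R)$ is discontinuous, because its kernel is not closed.
\end{proof}

\begin{remark}\label{rem:hypotheses}
The theorem of Solovay and Woodin shows that (ii) needs a hypothesis beyond ZFC. We do not know whether the bound on
$|A|$ can be dropped. It is not needed if $A$ itself has infinitely many irreducible representations of some finite
dimension, since Case~1 in the proof of Theorem~\ref{thm:equiv} then allows us to take $K=\CC^\NN/\omega$. This is the
situation treated in~\cite{AD}.
\end{remark}

\subsection{Two classes of $C^*$-algebras}

\noindent
Under either of two common regularity assumptions, the criterion can be tested on $A$ itself.

\begin{corollary}\label{cor:classes}
Let $A$ have real rank zero or finite nuclear dimension. If $A$ has only finitely many irreducible representations of each
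finite dimension, then every homomorphism from $A$ into a Banach algebra is continuous. Under CH, the converse holds.
\end{corollary}
\begin{proof}
The converse is contained in Remark~\ref{rem:hypotheses}. For the direct statement, fix~$n$. The ideal
$J:=\overline{T_n(A)}$ has finite codimension, and none of its closed ideals has a non-zero representation of dimension at
most~$n$. By Theorems~\ref{thm:equiv} and~\ref{thm:main}, it suffices to show that $J$ is $n$-thick.

Put $D:=\bigoplus_{m=n+1}^{2n+1}M_m(\CC)$. Then $1\in X_{n,N}(D)$ for some $N$, with all coefficients in~$D$.
Call a finite-dimensional $C^*$-algebra $G$ \textit{admissible\/} if all its simple summands have size greater
than~$n$. There is a unital $*$-homomorphism from $D$ into any such $G$, so the unit ball of $G$ lies in $X_{n,N}(G)$.

Let $A$ have real rank zero. This property passes to hereditary $C^*$-subalgebras and provides them with approximate
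identities of projections~\cite{BP}. Given a contraction $x\in J$, choose a projection $p\in J$ with
$\|x-px\|\le\frac12$, and let $J_0$ be the closed ideal generated by~$p$. As $T_n(J_0)$ is dense in $J_0$, there is a
projection $q\ge p$ in $J_0$ with $\dist(p,T_n(qAq))<1$. A representation of $qAq$ of dimension at most $n$ then
annihilates the full projection $p$, and so is zero. Perera and R{\o}rdam~\cite{PR} proved that a unital $C^*$-algebra of
real rank zero with this property contains a unital image of an admissible algebra. Hence $q\in X_{n,N}(A)$, and
$px=q\cdot px\in X_{n,N}(A)$.

Now let $A$, and therefore $J$, have nuclear dimension at most~$m$. By \cite[Propositions 2.5 and~3.2]{WZ2}, there is a
net of completely positive mappings $\psi_\nu\colon J\to G_\nu$ and $\phi_\nu\colon G_\nu\to J$, with $G_\nu$
finite-dimensional, such that $\phi_\nu\psi_\nu$ tends pointwise to the identity, each $\phi_\nu$ is a sum of $m+1$
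contractive order zero mappings, and the $\psi_\nu$ are contractive and asymptotically of order zero. By~\cite{WZ1}, a
completely positive contraction of order zero has the form $h\pi(\cdot)$, where $\pi$ is a $*$-homomorphism and $h$ is a
positive contraction commuting with its range. So there is no non-zero such mapping from $J$ into matrices of size at
most~$n$. By compactness, the components of $\psi_\nu$ in the summands of size at most $n$ tend to zero pointwise,
uniformly over these summands. We may thus assume that each $G_\nu$ is admissible.

If $h\pi(\cdot)\colon G_\nu\to J$ is one of the order zero mappings, then $\chi:=h^{1/(2n+2)}\pi(\cdot)$ is a contraction
into $J$ with $\chi(y_1)\cdots\chi(y_{2n+2})=h\pi(y_1\cdots y_{2n+2})$. Hence $h\pi(\cdot)$ maps the unit ball of $G_\nu$
into $X_{n,N}(A)$. Consequently, the unit ball of $J$ lies in the closure of $X_{n,(m+1)N}(A)$.
\end{proof}

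\subsection{$C^*$-Segal algebras}

\noindent
Let $(S,\|\cdot\|_S)$ be a $C^*$-Segal algebra in $A$, that is, a Banach algebra which is continuously included in $A$ as
a dense ideal; we allow $S=A$. By \cite[Lemma~2.4]{KM}, there is $l>0$ with $\|ax\|_S\le l\,\|a\|\,\|x\|_S$ for all
$a\in A$ and $x\in S$. The \textit{approximate ideal\/} $E:=AS=SA$ of Kauppi and Mathieu is closed in $S$ and dense in~$A$;
see \cite[Section~2.3]{KM}.

\begin{corollary}\label{cor:segal}
Let $S$ be a $C^*$-Segal algebra. If every algebraic quotient of $S$ satisfying a polynomial identity is
finite-dimensional, then every homomorphism from $S$ into a Banach algebra is continuous. The converse holds under CH if
$|S|\le2^{\aleph_0}$. If $S\ne A$, then both conditions fail, in ZFC.
\end{corollary}
\begin{proof}
For $S=A$, apply Theorems~\ref{thm:equiv} and~\ref{thm:main}. Let $S\ne A$. It is enough to show that $S^2$ has infinite
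codimension in $S$. For then $S/S^2$ is an infinite-dimensional commutative quotient, and a discontinuous linear
functional vanishing on $S^2$ is a homomorphism into $\CC$ with the zero product.

Suppose that $S/S^2$ is finite-dimensional. The kernel of the left action of $A$ on this space contains $S$ and is closed,
by Lemma~\ref{lem:basic}(i). Hence $E=AS\subseteq S^2$, and $E=AEA\subseteq(AS)(SA)=E^2$. So $E$ is a semiprime ideal
of~$A$.

We claim that the positive contractions in $E$ are bounded in $\|\cdot\|_S$. Otherwise, choose such elements $x_k$ with
$\|x_k\|_S\ge4^k$. Put $\eps_k:=2^{-k}/\|x_k\|_S$ and $x:=\sum_k\eps_kx_k\in E_+$. Then $x^{1/4}\in E$. As
$\eps_kx_k\le x\le1$, there are contractions $z_k\in A$ with $(\eps_kx_k)^{1/2}=z_kx^{1/4}$
\cite[Proposition~1.4.5]{P}. Therefore
\[
2^{k/2}\le\eps_k^{1/2}\|x_k\|_S=\|x_k^{1/2}z_kx^{1/4}\|_S\le l\,\|x^{1/4}\|_S\qquad(k\in\NN),
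\]
which is absurd. Since $E$ is semiprime, each contraction in $E$ has the form $y_1-y_2+iy_3-iy_4$ with positive
contractions $y_j\in E$. So the two norms are equivalent on $E$. Thus $E$ is both closed and dense in $A$, and $S=A$,
a contradiction.
\end{proof}

\end{document}
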